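\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}

\title{A construction of regular graphs with a given eigenvalue\\ and of graphs with a given spectral radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the eigenvalues of $k$-regular graphs for every $k\ge3$. They are exactly the totally real algebraic integers whose conjugates all lie in $[-k,k]$. The graphs come from an approximate solution of the eigenvalue equation, which is made exact by local swaps that preserve the sum over the neighbors of a vertex.

The same construction shows that a number $\lambda\ge12$ is the spectral radius of a graph if and only if it is a totally real algebraic integer with no conjugate of larger absolute value. We also determine the eigenvalues of the normalized Laplacian.
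\end{abstract}

\noindent{\bf Keywords:}~~inverse eigenvalue problem; regular graph; spectral radius; totally real algebraic integer; swapping

\bigskip

\section{Introduction}

A basic problem about the spectra of graphs is to decide which numbers can appear in them. (Our graphs are finite and simple, and eigenvalues refer to the adjacency matrix $A$ unless we say otherwise.) Since $A$ is a symmetric integer matrix, an eigenvalue $\lambda$ is an algebraic integer, and each conjugate of $\lambda$ is an eigenvalue of the same graph. In particular $\lambda$ is \emph{totally real}, meaning that all of its conjugates are real.

Whether anything more is needed depends on what we ask of the graph. There are three natural versions of the problem.
\begin{itemize}
\item Arbitrary graphs. Hoffman \cite{Hoffman75} asked whether every totally real algebraic integer is an eigenvalue of a graph. Estes \cite{Estes} proved that it is (see also \cite{BEG}), and Salez \cite{Salez} showed that the graph can be taken to be a tree.
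\item Graphs of a given degree. An eigenvalue of a $k$-regular graph has all of its conjugates in $[-k,k]$. For $k=2$ the converse is Kronecker's theorem. For $k\ge3$ much is known about the limit points of eigenvalues and the gaps between them \cite{AlonWei,KollarSarnak}, but these results do not say which numbers are attained.
\item The largest eigenvalue. The spectral radius of a graph has no conjugate of larger absolute value. For directed graphs, where the conjugates need not be real, Lind \cite{Lind} proved the converse. For undirected graphs the limit points were found by Hoffman \cite{Hoffman72} and Shearer \cite{Shearer}, and the graphs with spectral radius at most $\sqrt{2+\sqrt5}$ have been classified \cite{BN,CDG}. The question of which numbers are attained has gained importance because its answer governs the number of equiangular lines with a fixed angle \cite{JP,JTYZZ}.
\end{itemize}

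We solve the second problem for every $k\ge3$, and the third for all $\lambda\ge12$. In both cases the necessary condition above is sufficient. To our knowledge this was not known for any $k\ge3$, even with maximum degree $k$ in place of regularity, nor for spectral radii above any threshold. The constructions in \cite{BEG,Estes,Salez} are free to use vertices of very large degree, which also creates large eigenvalues. Here the degree of the graph must stay fixed while the degree of $\lambda$ over $\mathbb{Q}$ is arbitrary.

One step of our proof resembles an idea of Butler and Grout \cite{BG}, who built cospectral graphs for the normalized Laplacian by swapping one bipartite subgraph for another. They check the eigenvalue equation one vertex at a time, and the swap goes unnoticed because a vertex sees its neighbors only through a sum. Their large families come from repeating one small move, which trades $K_{1,p}\cup K_{1,q}$ for another such union with the same $p+q$, until a normal form is reached. We apply a similar move to the entries of an eigenvector: neighbors with entries $w,w'$ are traded for neighbors with entries $w+t,w'-t$. Repeating this move reduces every possible obstruction to a normal form, which then has to vanish.

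Section~\ref{sec:swap} contains the construction. It turns a smooth solution of a continuous problem into a finite graph. We apply it to regular graphs in Section~\ref{sec:regular} and to spectral radii in Section~\ref{sec:radius}. Section~\ref{sec:applications} has applications to the Laplacian matrices and to equiangular lines, and Section~\ref{sec:comments} lists what remains open.

\section{Swapping neighbors}\label{sec:swap}

An eigenvector for $\lambda$ comes with eigenvectors for all the conjugates of $\lambda$, and we will build them together. Let $\lambda\ne0$ be a totally real algebraic integer, and let $\mu_1=\lambda^2,\mu_2,\ldots,\mu_d$ be the distinct conjugates of $\lambda^2$. Put
\[
\lambda_i=\sqrt{\mu_i}>0,\qquad T=\mathrm{diag}(\lambda_1,\ldots,\lambda_d).
\]
Each $\lambda_i$ is the absolute value of a conjugate of $\lambda$. We look for a graph and a map $f$ from its vertices to $\R^d$ such that at every vertex $a$
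\begin{equation}\label{eq:vertex}
\sum_{b\sim a}f(b)=Tf(a).
\end{equation}

A \emph{star} of degree $k$ is a tuple $\sigma=(u;w_1,\ldots,w_k)$ of vectors in $\R^d$ with $w_1+\cdots+w_k=Tu$. We call $u$ its \emph{center} and the $w_j$ its \emph{leaves}. The stars of degree $k$ form a vector space, on which we use $u,w_1,\ldots,w_{k-1}$ as coordinates.

\begin{theorem}\label{thm:swap}
Let $\K$ be a finite set of integers, each at least $3$ and none equal to any $\lambda_i$. Let $\Omega\subseteq\R^d$ be nonempty, open and convex. Suppose the following hold.
\begin{itemize}
\item[(A)] For each $k\in\K$ there is a nonnegative Schwartz function $p_k$ on the stars of degree $k$, which is invariant under permuting the leaves and vanishes unless the center and all leaves lie in $\Omega$. Further, the function
\[
e(u,w)=\sum_{k\in\K}k\int p_k(u;w,w_2,\ldots,w_k)\,dw_2\cdots dw_{k-1}
\]
satisfies $e(u,w)=e(w,u)>0$ for all $u,w\in\Omega$.
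\item[(B)] There are a closed subset $\Omega_0$ of $\R^d$ contained in $\Omega$, positive constants $C$, $\delta$ and $\theta<1$, and a function $\Phi\ge0$ on $\Omega\times\Omega$ with
\[
C^{-1}(|v|+|u|)-C\le\Phi(v,u)\le C(|v|+|u|+1),
\]
which have this property. For all $v,u\in\Omega$ there is a $k\in\K$ such that every $z$ within distance $\delta$ of $(Tu-v)/(k-1)$ lies in $\Omega_0$ and satisfies
\[
\Phi(u,z)\le\theta\,\Phi(v,u)+1.
\]
\end{itemize}
Then there are a bipartite graph with all degrees in $\K$ and a map $f$ from its vertices to $\Omega$ such that \eqref{eq:vertex} holds and the first coordinate of $f$ is not identically zero.
\end{theorem}

Condition (A) says that stars with real entries can be fitted together on average. Condition (B) says that, starting from any edge, we can keep attaching stars so as to steer the values back into a bounded region.

To get a finite graph we restrict the entries to lattices. Let
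\[
\Lambda=\{(g(\mu_1),\ldots,g(\mu_d)):g\in\Z[x]\}.
\]
Because $\lambda^2$ is an algebraic integer of degree $d$, this is a lattice of rank $d$ with $T^2\Lambda\subseteq\Lambda$. For a positive integer $N$ put $X=N^{-1}\Lambda$ and $Y=TX$, so that $T$ maps each of $X$ and $Y$ into the other. We treat $X$ and $Y$ as disjoint sets, the two \emph{sides}, and call their elements \emph{labels}. A \emph{lattice star} has its center on one side and its leaves on the other.

A finite list of lattice stars is \emph{balanced} if, for all $x\in X$ and $y\in Y$, the number of times $y$ is a leaf of a star with center $x$ equals the number of times $x$ is a leaf of a star with center $y$.

\begin{example}
Let $\lambda=\sqrt7$ and $N=1$, so $X=\Z$ and $Y=\lambda\Z$. With centers in $X$, take $(3;\lambda,\lambda,\lambda)$ once and $(2;\lambda,\lambda,0)$ three times. With center in $Y$, take $(\lambda;2,2,3)$ three times. Add the negatives of these seven stars. Finally add $(0;0,0,0)$ once, with center in $X$, and $(0;2,-2,0)$ three times, with center in $Y$. This list is balanced, and it describes a cubic graph on $18$ vertices with eigenvalue $\sqrt7$.
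\end{example}

In general we will not write the list down. We show instead that nothing obstructs it. Let $\cS$ be a finite set of lattice stars. A \emph{potential} for $\cS$ is a real function $h(u,w)$ of two labels on opposite sides, with $h(w,u)=-h(u,w)$, such that
\[
h(\sigma):=\sum_jh(u,w_j)\ge0\qquad\mbox{for every }\sigma=(u;w_1,\ldots,w_k)\in\cS.
\]
Part (a) of the next lemma is the usual way of gluing a finite graph from matching counts, as in Leighton's theorem \cite{Leighton}.

\begin{lemma}\label{lem:help}
The following hold.
\begin{itemize}
\item[(a)] Given a nonempty balanced list, there are a bipartite graph and a map $f$ satisfying \eqref{eq:vertex} such that the stars formed by the values of $f$ at a vertex and its neighbors are, up to the order of the leaves, exactly those in the list.
\item[(b)] If $\sigma_0\in\cS$ and every potential for $\cS$ has $h(\sigma_0)=0$, then some balanced list of stars from $\cS$ contains $\sigma_0$.
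\end{itemize}
\end{lemma}

\begin{proof}
For (a), make one vertex for each star in the list, and let $f$ be its center. Give the vertex one half-edge for each leaf, marked with the pair in $X\times Y$ formed by the center and that leaf. Each mark occurs equally often on the two sides, so the half-edges can be matched to form a bipartite multigraph satisfying \eqref{eq:vertex}. Let $m$ be its largest edge multiplicity. Replace each vertex by $m$ copies, and each edge of multiplicity $r$ by a simple $r$-regular bipartite graph between the copies of its ends.

For (b), let $\partial\sigma$ be the integer vector indexed by $X\times Y$ that counts the marks of $\sigma$, with a plus sign if the center is in $X$ and a minus sign otherwise. A list is balanced exactly when these vectors sum to zero, and $h(\sigma)$ is the inner product of $h$ with $\partial\sigma$. By Farkas' lemma over $\mathbb{Q}$, the vector $-\partial\sigma_0$ is a nonnegative rational combination of the $\partial\sigma$ with $\sigma\in\cS$. Now clear denominators.
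\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:swap}]
We first fix some objects that do not depend on $N$. By (B) there is a compact set $K_0\subseteq\Omega_0$ that contains $v$ and $u$ whenever $v,u\in\Omega_0$ and $\Phi(v,u)\le1+1/(1-\theta)$. By (A) there is a star $\sigma_*$, of degree $k_*$ say, with $p_{k_*}(\sigma_*)>0$. Choose compact convex sets $K,K'\subseteq\Omega$ such that $K$ contains $K_0$, the entries of $\sigma_*$ are interior to $K$, and $K$ is interior to $K'$.

Since $e>0$, every pair $(u,w)\in K'\times K'$ extends to a star $(u;w,w_2,\ldots,w_k)$ at which $p_k$ is positive. By continuity and compactness there are $c,r>0$ such that this star can always be chosen with $p_k\ge c$ throughout its $r$-neighborhood. We decrease $c$ and $r$ so that the same is true of $\sigma_*$. Call a star of degree $k$ \emph{heavy} if $p_k\ge c$ there. Heavy stars form a bounded set and have their entries in $\Omega$.

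Now let $N$ be large. Let $\cS$ consist of the lattice stars with degree in $\K$ whose entries lie in $\Omega$ and have norm at most $N^2$. Let $h$ be a potential for $\cS$, and let $M$ be the maximum of $|h(u,w)|$ over labels $u,w\in\Omega$ on opposite sides with norm at most $N$. We will show that $M=0$. Implied constants below do not depend on $N$ or $h$. A quantity is \emph{negligible} if it is $O(N^{-m})$ for every $m$.

\medskip\noindent\emph{Step 1: $h$ is almost zero on heavy stars.}
Give a lattice star $\sigma$ of degree $k$ the weight $\omega(\sigma)=\nu^{k-2}p_k(\sigma)$, where $\nu$ is the covolume of the lattice containing its leaves. Fix labels $u,w$ on opposite sides. The weighted number of times that $w$ is a leaf of a star with center $u$ is
\begin{equation}\label{eq:riemann}
\sum_{k\in\K}k\,\nu^{k-2}\sum_{w_2,\ldots,w_{k-1}}p_k(u;w,w_2,\ldots,w_k).
\end{equation}
Here $w_2,\ldots,w_{k-1}$ range freely over the side of $w$, because $w_k$ then lies on that side automatically.

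For a Schwartz function $F$ and a lattice $\Gamma$, Poisson summation says that the Riemann sum of $F$ over $N^{-1}\Gamma$ equals $\int F$ plus the sum of $\widehat F(N\xi)$ over the nonzero $\xi$ in the dual lattice. The functions $p_k(u;w,\cdot)$ form a bounded family in Schwartz space. So \eqref{eq:riemann} differs from $e(u,w)$ by a negligible amount, uniformly in $u$ and $w$. This stays true if we keep only the set $\cS_1\subseteq\cS$ of stars whose entries have norm at most $N$, since the other stars have negligible total weight.

It follows that
\[
\sum_{\sigma\in\cS_1}\omega(\sigma)h(\sigma)=\sum_{x,y}h(x,y)\big(e(x,y)-e(y,x)+\mbox{negligible}\big),
\]
where the sum runs over the $O(N^{4d})$ pairs $(x,y)\in X\times Y$ in $\Omega\times\Omega$ with $|x|,|y|\le N$. As $e$ is symmetric, the right side is at most a negligible multiple of $M$. Every term on the left is nonnegative, and a heavy star has weight at least $N^{-O(1)}$. So there is a negligible $\varepsilon$, independent of $h$, such that
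\begin{equation}\label{eq:heavy}
0\le h(\sigma)\le\varepsilon M\qquad\mbox{for every heavy lattice star }\sigma.
\end{equation}

\medskip\noindent\emph{Step 2: swaps bring $h$ to a normal form.}
Let $u,w\in K'$ be labels on opposite sides. Fix a basis $b_1,\ldots,b_d$ of $\Lambda$ or $T\Lambda$, according to the side of $w$, and let $t,t'$ be among the vectors $\pm b_i/N$. Take the star chosen above for $(u,w)$, round $w_2,\ldots,w_{k-1}$ to the lattice, and adjust $w_k$. This gives a lattice star $(u;w,w_2,\ldots,w_k)$ within $O(1/N)$ of the chosen one.

We swap its first three leaves for each of the triples
\begin{align*}
&(w+t+t',\,w_2-t,\,w_3-t'), &&(w+t,\,w_2-t,\,w_3),\\
&(w+t',\,w_2,\,w_3-t'), &&(w,\,w_2,\,w_3).
\end{align*}
The sum of the leaves does not change, so we obtain four heavy lattice stars. Add their values under $h$ with the signs $+,-,-,+$. Only the first leaves survive, and \eqref{eq:heavy} gives
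\begin{equation}\label{eq:second}
|h(u,w+t+t')-h(u,w+t)-h(u,w+t')+h(u,w)|\le2\varepsilon M.
\end{equation}

Choose $y_0\in Y$ so that $y_0$ and all the points $y_j=y_0+b_j/N$ lie in $K$. Let $\ell_0,\ldots,\ell_d$ be the barycentric coordinates with respect to $y_0,\ldots,y_d$. These are affine functions, and they are $O(N)$ on $K$. Any $y\in Y\cap K$ can be reached from $y_0$ by $O(N)$ steps $\pm b_j/N$ that follow the segment between them, and so stay in $K'$. Let $x\in X\cap K$. By \eqref{eq:second}, each such step changes $h(x,\cdot)$ by $\pm(h(x,y_j)-h(x,y_0))+O(N\varepsilon M)$. Therefore
\[
h(x,y)=\sum_{j=0}^d\ell_j(y)h(x,y_j)+O(N^2\varepsilon M).
\]
The same argument, with the sides exchanged, applies to each function $h(\cdot,y_j)$. Substituting, we find a matrix $P$, vectors $\alpha,\beta$ and a number $\gamma$ such that for all $x\in X\cap K$ and $y\in Y\cap K$
\begin{equation}\label{eq:normal}
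h(x,y)=H(x,y)+O(N^3\varepsilon M),\qquad H(x,y)=x^{\top}Py+\alpha^{\top}x+\beta^{\top}y+\gamma.
\end{equation}

\medskip\noindent\emph{Step 3: the normal form is almost zero.}
There is a fixed ball around the center of $\sigma_*$ in which every label, on either side, is the center of a heavy lattice star of degree $k_*$ with entries in $K$. Since $H$ is affine in each variable, its sum over such a star depends only on the sum of the leaves. So \eqref{eq:heavy} and \eqref{eq:normal} show that the polynomials
\begin{equation}\label{eq:two}
x\mapsto H(x,Tx/k_*)\qquad\mbox{and}\qquad y\mapsto H(Ty/k_*,y)
\end{equation}
are $O(N^3\varepsilon M)$ at the points of $X$ and $Y$, respectively, in this ball. They have degree at most two, and each lattice comes within $O(1/N)$ of every point. Hence their coefficients are $O(N^3\varepsilon M)$.

The linear map that sends $(P,\alpha,\beta,\gamma)$ to the pair \eqref{eq:two} does not depend on $N$, and it is injective. Indeed, suppose that both polynomials vanish.
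\begin{itemize}
\item The constant terms give $\gamma=0$.
\item The linear terms give $k_*\alpha+T\beta=0=T\alpha+k_*\beta$. No $\lambda_i$ equals $k_*$, so $\alpha=\beta=0$.
\item The quadratic terms give $\lambda_jP_{ij}+\lambda_iP_{ji}=0=\lambda_iP_{ij}+\lambda_jP_{ji}$ for all $i,j$. The $\lambda_i$ are positive and distinct, so $P=0$.
\end{itemize}
Thus the coefficients of $H$ are $O(N^3\varepsilon M)$, and
\begin{equation}\label{eq:core}
|h(u,w)|=O(N^3\varepsilon M)\qquad\mbox{for all labels $u,w\in K$ on opposite sides.}
\end{equation}

\medskip\noindent\emph{Step 4: $h$ is zero.}
Let $v,u\in\Omega$ be labels on opposite sides with norm at most $N$, and take $k$ from (B). The vector $Tu-v$ lies on the side of $v$. So it is a sum of labels $w_2,\ldots,w_k$ on that side, each within $O(1/N)$ of $(Tu-v)/(k-1)$. By (B), each $w_j$ lies in $\Omega_0$ and $\Phi(u,w_j)\le\theta\Phi(v,u)+1$. The star $(u;v,w_2,\ldots,w_k)$ belongs to $\cS$, so
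\[
h(v,u)=-h(u,v)\le\sum_{j=2}^kh(u,w_j).
\]
Apply the same argument to each pair $(u,w_j)$, and continue. Throughout this process $\Phi$ is $O(N)$, so all the stars used belong to $\cS$. After $O(\log N)$ rounds, and at least two, every pair lies in $\Omega_0\times\Omega_0$ and has $\Phi\le1+1/(1-\theta)$. So every pair then lies in $K_0\times K_0$, and there are $N^{O(1)}$ of them. Now \eqref{eq:core} gives $h(v,u)\le N^{O(1)}\varepsilon M$.

This also holds with $v$ and $u$ exchanged, so $M\le N^{O(1)}\varepsilon M$. Since $\varepsilon$ is negligible, $M=0$ when $N$ is large enough.

\medskip
To finish, let $\sigma_0$ be a heavy lattice star whose center has nonzero first coordinate; such stars exist near $\sigma_*$. Every potential for $\cS$ has $h(\sigma_0)=0$, so Lemma~\ref{lem:help} produces the graph.
\end{proof}

The alternating sum in Step 2 is of the same kind as the null designs of Graver and Jurkat \cite{GJ}. Correcting an approximate solution from a reserve of local moves is also a familiar strategy in design theory. What keeps the argument short here is that the error in Step 1 is smaller than every power of $N$, so the later steps can afford polynomial losses.

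\section{Eigenvalues of regular graphs}\label{sec:regular}

The simplest case of Theorem~\ref{thm:swap} has a single degree and no restriction on the entries. It gives the following.

\begin{theorem}\label{thm:regular}
Let $k\ge3$. For a number $\lambda$ the following are equivalent.
\begin{itemize}
\item[(a)] $\lambda$ is an eigenvalue of a connected bipartite $k$-regular graph.
\item[(b)] $\lambda$ is an eigenvalue of a graph with maximum degree at most $k$.
\item[(c)] $\lambda$ is a totally real algebraic integer whose conjugates all lie in $[-k,k]$.
\end{itemize}
\end{theorem}

For example, every totally real algebraic integer with conjugates in $[-3,3]$ is an eigenvalue of a cubic graph, however large its degree over $\mathbb{Q}$ and however close its conjugates come to $\pm3$.

For condition (A) we will use the Gaussian waves on the regular tree (see \cite{CGHV,Elon}). For condition (B) we need a quadratic form that shrinks as we move away from an edge. For $0<\rho<1$ let
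\[
Q_\rho(a,b)=\tfrac12(a-\rho b)^2+(1-\rho^2)b^2,
\]
which is positive definite.

\begin{lemma}\label{lem:shrink}
If $|\tau|\le\frac12$ and $c=\rho b-\tau(a-\rho b)$, then
\[
Q_\rho(b,c)\le\Big(1-\frac{1-\rho^2}{12}\Big)Q_\rho(a,b).
\]
\end{lemma}

\begin{proof}
Put $r=a-\rho b$ and $r'=b-\rho c$. Both $r'^2+(1-\rho^2)c^2$ and $\tau^2r^2+(1-\rho^2)b^2$ equal $b^2-2\rho bc+c^2$. Hence
\[
Q_\rho(a,b)-Q_\rho(b,c)=(\tfrac12-\tau^2)r^2+\tfrac12r'^2\ge\tfrac14(r^2+r'^2).
\]
Also $(1-\rho^2)b=r'-\rho\tau r$, so $(1-\rho^2)^2b^2\le2(r^2+r'^2)$. This gives $Q_\rho(a,b)\le3(r^2+r'^2)/(1-\rho^2)$, and the lemma follows.
\end{proof}

Below, $u(i)$ is the $i$th coordinate of a vector $u$. We write $g_\rho$ for the joint density of two standard Gaussians with correlation $\rho$. It is positive and symmetric in its two arguments.

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
It is clear that (a) implies (b) and that (b) implies (c). Assume (c). The graph $K_{k,k}$ has eigenvalues $0$ and $\pm k$, so we may suppose $\lambda\ne0,\pm k$. Then $\rho_i=\lambda_i/k$ lies in $(0,1)$ for each $i$. We check the conditions of Theorem~\ref{thm:swap} with $\K=\{k\}$ and $\Omega=\Omega_0=\R^d$.
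\begin{itemize}
\item For (A): We choose a random star, treating the $d$ coordinates independently. For coordinate $i$ take independent standard Gaussians $Z_0,Z_1,\ldots,Z_k$. Let $\bar Z$ be the mean of $Z_1,\ldots,Z_k$ and let $\eta_j=\sqrt{k/(k-1)}\,(Z_j-\bar Z)$. The $\eta_j$ have variance $1$ and sum $0$. Put
\[
u(i)=Z_0,\qquad w_j(i)=\rho_iZ_0+\sqrt{1-\rho_i^2}\,\eta_j.
\]
Then $\sum_jw_j(i)=\lambda_iu(i)$, as required. The vector $(u,w_1,\ldots,w_{k-1})$ is a nondegenerate Gaussian, and we let $p_k$ be its density. We get $e(u,w)=k\prod_ig_{\rho_i}(u(i),w(i))$, which is symmetric and positive.
\item For (B): Let $\Phi(v,u)=\big(\sum_iQ_{\rho_i}(v(i),u(i))\big)^{1/2}$, which is a norm on $\R^{2d}$. The vector $z=(Tu-v)/(k-1)$ has coordinates
\[
z(i)=\rho_iu(i)-\frac{v(i)-\rho_iu(i)}{k-1}.
\]
Since $1/(k-1)\le\frac12$, Lemma~\ref{lem:shrink} gives $\Phi(u,z)\le\theta\Phi(v,u)$ for a constant $\theta<1$. If $\delta$ is small, moving $z$ by at most $\delta$ changes $\Phi(u,z)$ by at most $1$.
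\end{itemize}
Theorem~\ref{thm:swap} now gives a bipartite $k$-regular graph on which the first coordinate of $f$ is an eigenvector for $\lambda_1=|\lambda|$. Some component has this eigenvalue, and being bipartite it also has the eigenvalue $-|\lambda|$.
\end{proof}

\section{Spectral radii of graphs}\label{sec:radius}

To make $\lambda$ the largest eigenvalue we need the first coordinate of $f$ to be positive. This is impossible in a regular graph unless $\lambda$ is an integer, so the degrees must now vary.

\begin{theorem}\label{thm:radius}
Let $\lambda\ge12$. Then $\lambda$ is the spectral radius of a graph if and only if it is a totally real algebraic integer and every conjugate $\lambda'$ of $\lambda$ satisfies $|\lambda'|\le\lambda$. The graph can be taken to be connected and bipartite.
\end{theorem}

Throughout this section we let
\[
I=(0.59,1.41),\qquad\K=\{k\in\Z:7\le k\le2\lambda\}.
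\]
The first lemma handles the positive coordinate, and the second lets us attach the other coordinates to it.

\begin{lemma}\label{lem:positive}
Let $\lambda\ge12$ be real. For $k\in\K$ there are smooth functions $q_k\ge0$ on the spaces $\{(x;y_1,\ldots,y_k):\sum_jy_j=\lambda x\}$ of real tuples, invariant under permuting the $y_j$ and vanishing unless all entries lie in $I$, such that
\[
\sum_{k\in\K}k\int q_k(x;y,y_2,\ldots,y_k)\,dy_2\cdots dy_{k-1}=\phi(x)\phi(y)
\]
for a function $\phi$ that is positive on $I$.
\end{lemma}

\begin{proof}
We use the known fact \cite{GR} that for each $m\ge2$ there are $m$ random variables, each uniform on $[0,1]$, whose sum is always $m/2$. Namely, for $U$ uniform, use pairs $U,1-U$ and at most one triple $U,\{U+\frac12\},1-\{2U\}$, where braces denote the fractional part. An affine change gives $m$ uniform variables on any interval whose average is always its midpoint. Call these a \emph{block} on that interval.

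Let $J=[0.6,1.4]$ and let $\phi_0$ be the uniform density on $J$. Suppose that $n\ge9$ is an integer and $n-2<s<n$. Put $\alpha=(n-s)/5$ and $\beta=(s-n+2)/5$, so that $\alpha+\beta=0.4$. Cut $J$ into a left part $J_1$ of length $2\beta$ and a right part $J_2$ of length $2\alpha$. Their midpoints are $1-\alpha$ and $1+\beta$. Form a random list as follows.
\begin{itemize}
\item With probability $\beta/0.4$, take a block of $5$ on $J_1$ and a block of $n-5$ on $J$.
\item With probability $\alpha/0.4$, take a block of $5$ on $J_2$ and a block of $n-7$ on $J$.
\end{itemize}
The sum of the list is $n-5\alpha=s$ in the first case and $n-2+5\beta=s$ in the second. The two probabilities are proportional to the lengths of $J_1$ and $J_2$, so the expected number of entries per unit length is a multiple of $\phi_0$. This multiple is $s\phi_0$, because $\phi_0$ has mean $1$.

Next we smooth the list. Let $\psi$ be an even smooth probability density that is positive exactly on $(-0.005,0.005)$. If the list has length $k$, take independent $\xi_1,\ldots,\xi_k$ with density $\psi$ and add $\xi_j-\xi_{j+1}$ to the $j$th entry, with indices modulo $k$. Then put the entries in random order. The sum is still $s$, all entries lie in $I$, and the expected number of entries per unit length is $s\phi$, where $\phi=\phi_0*\psi*\psi$. This function is smooth and is positive exactly on $I$.

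Let $q_{n,k}(s;\cdot)$ be the density of the first $k-1$ entries, restricted to the event that the length is $k$. It is smooth jointly in $s\in(n-2,n)$ and the entries. This is because $(\xi_j-\xi_{j+1})_{j<k}$ has a smooth compactly supported density, while the two probabilities and the entries before smoothing are affine functions of $s$.

Finally choose smooth functions $\vartheta_n\ge0$ for $n\ge9$, with compact support in $(n-2,n)$, whose sum is $1$ on $[7.08,\infty)$. This range contains $\lambda x$ for all $x\in I$. Put
\[
q_k(x;y_1,\ldots,y_k)=\frac{\phi(x)}{\lambda x}\sum_n\vartheta_n(\lambda x)\,q_{n,k}(\lambda x;y_1,\ldots,y_{k-1}),
\]
and $q_k=0$ for $x\notin I$. The lengths that occur lie between $7$ and $1.41\lambda+2\le2\lambda$. The sum in the statement equals $\frac{\phi(x)}{\lambda x}\cdot\lambda x\,\phi(y)$, as required.
\end{proof}

\begin{lemma}\label{lem:gauss}
Let $k\ge7$ and $y_1,\ldots,y_k\in[0.59,1.41]$. There is a centered Gaussian vector $(\eta_1,\ldots,\eta_k)$ such that each $\eta_j$ has variance $1$, $\sum_jy_j\eta_j=0$, and $(\eta_1,\ldots,\eta_{k-1})$ is nondegenerate. Its covariance is a smooth function of the $y_j$ and respects permutations of the indices.
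\end{lemma}

\begin{proof}
Let $S=\sum_jy_j^2$. Since $1.41^2<6\cdot0.59^2$, we have $S>2y_j^2$ for every $j$. Using a formula from survey sampling \cite{Durbin}, give the edge $jl$ of $K_k$ the positive weight
\[
c_{jl}=\frac{y_j^2y_l^2}{R}\bigg(\frac1{S-2y_j^2}+\frac1{S-2y_l^2}\bigg),\qquad\mbox{where}\quad R=1+\sum_{m=1}^k\frac{y_m^2}{S-2y_m^2}.
\]
Then
\[
\sum_{l\ne j}c_{jl}=\frac{y_j^2}{R}\bigg(\frac{S-y_j^2}{S-2y_j^2}+\sum_{l\ne j}\frac{y_l^2}{S-2y_l^2}\bigg)=y_j^2.
\]
So the Laplacian of this weighted graph is positive semidefinite, has diagonal entries $y_j^2$, and has kernel spanned by the all-ones vector. Take it as the covariance of $(y_1\eta_1,\ldots,y_k\eta_k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
The condition is necessary because the conjugates of an eigenvalue are eigenvalues. Suppose that it holds. If $\lambda^2$ is an integer we can use $K_{1,\lambda^2}$. Otherwise $d\ge2$ and no $\lambda_i$ is an integer. The $\lambda_i$ are distinct and at most $\lambda_1=\lambda$, so $\rho_i=\lambda_i/\lambda$ lies in $(0,1)$ for $i\ge2$. We check the conditions of Theorem~\ref{thm:swap} with
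\[
\Omega=I\times\R^{d-1},\qquad\Omega_0=[0.7,1.1]\times\R^{d-1}.
\]
\begin{itemize}
\item For (A): Write $(x;y_1,\ldots,y_k)$ for the first coordinates of a star. Given these, choose the coordinates $i=2,\ldots,d$ independently. For each one take a standard Gaussian $Z$ and an independent vector $\eta$ from Lemma~\ref{lem:gauss}, and put
\[
u(i)=xZ,\qquad w_j(i)=y_j\Big(\rho_iZ+\sqrt{1-\rho_i^2}\,\eta_j\Big).
\]
Then $\sum_jw_j(i)=\rho_i\lambda xZ=\lambda_iu(i)$, so this is a star. Let $p_k$ be $q_k(x;y_1,\ldots,y_k)$ times the conditional density of the other coordinates of $u,w_1,\ldots,w_{k-1}$.

That conditional density is a nondegenerate Gaussian whose covariance varies smoothly over the compact support of $q_k$. So $p_k$ is a Schwartz function, and it is invariant under permuting the leaves. Given the first coordinates, the pair $(u(i)/x,\,w_1(i)/y_1)$ always has density $g_{\rho_i}$. Hence by Lemma~\ref{lem:positive}
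\[
e(u,w)=\phi(u(1))\,\phi(w(1))\prod_{i=2}^d\frac{g_{\rho_i}\big(u(i)/u(1),\,w(i)/w(1)\big)}{u(1)\,w(1)},
\]
which is symmetric and positive on $\Omega\times\Omega$.

\item For (B): Write $\tilde u(i)=u(i)/u(1)$ and let
\[
\Phi(v,u)=\Big(\sum_{i\ge2}Q_{\rho_i}(\tilde v(i),\tilde u(i))\Big)^{1/2}.
\]
This has the required size, as first coordinates lie in $I$. Given $v,u\in\Omega$, put $L=\lambda u(1)-v(1)$. Then $5.67<L<1.41\lambda$, so $k=\lceil L\rceil+1$ belongs to $\K$. The vector $z=(Tu-v)/(k-1)$ has $\frac56<z(1)\le1$, and for $i\ge2$
\[
\tilde z(i)=\frac{\lambda_iu(i)-v(i)}{L}=\rho_i\tilde u(i)-\frac{v(1)}{L}\big(\tilde v(i)-\rho_i\tilde u(i)\big).
\]
Since $v(1)/L<\frac12$, Lemma~\ref{lem:shrink} gives $\Phi(u,z)\le\theta_0\Phi(v,u)$ for a constant $\theta_0<1$.

Now move $z$ by at most $\delta\le0.1$. It stays in $\Omega_0$, and each $\tilde z(i)$ changes by $O(\delta)(1+|\tilde z(i)|)$. So the new value of $\Phi(u,z)$ is at most $(1+O(\delta))\theta_0\Phi(v,u)+O(\delta)$. For small $\delta$ this is the bound in (B).
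\end{itemize}
Theorem~\ref{thm:swap} gives a bipartite graph on which the first coordinate of $f$ is a positive eigenvector for $\lambda$. By the Perron--Frobenius theorem, every component of this graph has spectral radius $\lambda$.
\end{proof}

\section{Other matrices and equiangular lines}\label{sec:applications}

Let $D$ be the diagonal matrix of degrees. For a regular graph the spectrum of $A$ determines the spectra of the Laplacian $D-A$, the signless Laplacian $D+A$ and the normalized Laplacian $\mathcal{L}=D^{-1/2}(D-A)D^{-1/2}$. So Theorem~\ref{thm:regular} settles the same problem for these matrices.

\begin{corollary}
Let $k\ge3$.
\begin{itemize}
\item[(a)] The eigenvalues of $D-A$, over all graphs with maximum degree at most $k$, are exactly the totally real algebraic integers whose conjugates all lie in $[0,2k]$. The same holds for $D+A$.
\item[(b)] The eigenvalues of $\mathcal{L}$, over all graphs without isolated vertices, are exactly the totally real algebraic numbers whose conjugates all lie in $[0,2]$.
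\end{itemize}
\end{corollary}

\begin{proof}
The matrices $D\pm A$ have integer entries and spectrum in $[0,2k]$. The matrix $\mathcal{L}$ has spectrum in $[0,2]$ and is similar to the rational matrix $D^{-1}(D-A)$. So the conditions are necessary.

For a number $\nu$ as in (a), apply Theorem~\ref{thm:regular} to $k-\nu$ or $\nu-k$. For a number $\nu$ as in (b), choose an integer $m\ge3$ such that $m(1-\nu)$ is an algebraic integer. Its conjugates lie in $[-m,m]$, so it is an eigenvalue of an $m$-regular graph. That graph has $\nu$ as an eigenvalue of $\mathcal{L}$.
\end{proof}

Let $N_\alpha(n)$ be the largest number of lines through the origin of $\R^n$ such that any two of them meet at the angle $\arccos\alpha$. Put $\lambda=(1-\alpha)/(2\alpha)$. Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ}, proving a conjecture of Jiang and Polyanskii \cite{JP}, showed the following for fixed $\alpha\in(0,1)$. If $\lambda$ is the spectral radius of a graph, and the smallest such graph has $m$ vertices, then $N_\alpha(n)=\lfloor m(n-1)/(m-1)\rfloor$ for all large $n$. Otherwise $N_\alpha(n)=n+o(n)$. Since $\lambda\ge12$ exactly when $\alpha\le1/25$, Theorem~\ref{thm:radius} tells us which case occurs for all these angles.

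\begin{corollary}
Let $0<\alpha\le1/25$. Then $\lim_{n\to\infty}N_\alpha(n)/n>1$ if and only if $(1-\alpha)/(2\alpha)$ is a totally real algebraic integer with no conjugate of larger absolute value.
\end{corollary}

\section{Concluding remarks}\label{sec:comments}

Theorem~\ref{thm:regular} covers every degree $k\ge3$, but Theorem~\ref{thm:radius} leaves open the range $\sqrt{2+\sqrt5}<\lambda<12$. The number $12$ comes from the choices in Lemma~\ref{lem:positive} and is surely not best possible.

Some lower bound on $\lambda$ is needed, however. An interval of length greater than $4$ contains infinitely many complete sets of conjugate algebraic integers, while an interval of length less than $4$ contains only finitely many (see \cite{Robinson}). So infinitely many such sets lie in $[-1.9995,\,2.001]$ and have their largest member above $2$. That member satisfies the arithmetic condition of Theorem~\ref{thm:radius}, but no graph has spectral radius in $(2,\,2.006)$ \cite{BN,CDG}. We do not know the true threshold.

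Our proof finds a balanced list through Farkas' lemma, and we have not estimated the size of the resulting graph. It would be useful to have good bounds in terms of the minimal polynomial of $\lambda$, since the size of the smallest graph determines the limit in the last corollary.

The construction also depends on closing up cycles, and it does not control the remaining eigenvalues of a regular graph. Two natural questions are therefore left. Which numbers are eigenvalues of trees with maximum degree $k$? And which numbers in $(2\sqrt{k-1},k)$ occur as the second largest eigenvalue of a $k$-regular graph?

\end{document}
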